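# Eventual regularity and a Leray structure theorem for the compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the isentropic compressible Navier–Stokes equations on $\mathbb T^d$, $d=2,3$, with constant viscosities and $\gamma>d/2$. We prove that every finite energy weak solution becomes regular after a time that depends only on its energy. From then on the density is bounded, the velocity is Hölder continuous in space, and the energy equality holds. The data may be large, unbounded and contain vacuum. For all $\gamma>1$ in two dimensions, and for $\gamma>3$ in three, the singular times form a set of dimension less than one.

## 1. Introduction

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\in\{2,3\}$, consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u, \tag{1.1}
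$$
where $P=\rho^\gamma$, $\gamma>d/2$, $\mu>0$ and $\nu:=2\mu+\lambda>0$. Put
$$
a(f,g)=\int\mu\nabla f:\nabla g+(\mu+\lambda)\operatorname{div}f\operatorname{div}g,\qquad E=\int\frac12\rho|u|^2+\frac{P}{\gamma-1}.
$$

A *weak solution* means a finite energy weak solution in the sense of [L, FNP]. Thus $\rho\ge0$, $u\in L^2_{\rm loc}([0,\infty);H^1)$, $E\le E_0<\infty$ a.e., and (1.1) holds in distributions. The continuity equation is renormalized:
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+\tilde b(\rho)\operatorname{div}u=0,\qquad \tilde b:=\rho b'-b, \tag{1.2}
$$
for $b\in C^1$ constant near infinity. Finally, the energy inequality holds:
$$
\mathfrak m:=-E'-a(u,u)\ge0\quad\text{in }\mathcal D'(0,\infty).
$$
Such solutions exist for all finite energy data [L, FNP, F]. After a rescaling and a Galilean transformation we assume $\int\rho=1$ and $\int\rho u=0$.

### Known results

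Leray [Le] proved that his weak solutions of the incompressible equations are regular after a finite time, and outside a closed null set of times. To my knowledge neither statement has been proved for (1.1) with general data, for any $\gamma$, even when $d=2$. The previous results are of three kinds.

* **Decay in the energy norm.** Weak solutions converge to equilibrium (Feireisl–Petzeltová [FP]). In bounded domains the convergence is exponential (Peng–Shi [PS]; Song–Xiong [SX] with potential forces). These results give no pointwise bounds.
* **Regularity for restricted data.** Global solutions with bounded density exist for small energy (Hoff [H], Huang–Li–Xin [HLX]) and, in two dimensions, for large bulk viscosity (Danchin–Mucha [DM]). The initial density must be bounded, and the thresholds depend on norms stronger than the energy.
* **Conditional results.** A bound on the density prevents blow-up (Desjardins [D] in two dimensions; Sun–Wang–Zhang [SWZ] in three, for $\lambda<7\mu$). Following He–Huang–Wang [HHW], Wu–Yao–Zhang [WYZ] proved exponential stability and persistence of vacuum for global strong solutions on $\mathbb T^3$, *assuming* $\sup_{t\ge0}\|\rho(t)\|_\infty<\infty$. See [LWZ] for bounded domains.

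### New results

Let $B=\nabla\Delta^{-1}$, which annihilates constants. Let $2^*=6$ if $d=3$ and $2^*=\infty$ if $d=2$. Call $t>0$ a **regular time** if, on some open interval $I\ni t$,
$$
\rho\in L^\infty(I\times\mathbb T^d),\qquad u-\nu^{-1}BP\in L^\infty(I;H^s)\ \text{ for all }s<2,\qquad \mathfrak m|_I=0. \tag{1.3}
$$
Then $u\in L^\infty(I;W^{1,r})$ for all $r<2^*$, so $u$ is Hölder continuous in $x$. Smoothness cannot be expected, since jumps in the density persist [H]. Let $\Sigma$ be the set of times $t>0$ that are not regular. It is closed in $(0,\infty)$.

**Theorem 1 (eventual regularity).** *Let $\gamma>d/2$. There are $T_*,C,c>0$, depending only on $d,\gamma,\mu,\lambda,E_0$, such that every weak solution has the following properties.*

*(a) Every $t\ge T_*$ is regular.*

*(b) For a.e. $t\ge T_*$ and every $r<2^*$,*
$$
\|\rho(t)\|_\infty\le1+Ce^{-ct},\qquad \|\rho(t)-1\|_r+\|u(t)\|_{W^{1,r}}\le C_re^{-c_rt}.
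$$

*(c) The measure $\mathcal V(t)=|\{\rho(t)=0\}|$ of the vacuum satisfies*
$$
C^{-1}e^{-t/\nu}\mathcal V(T_*)\le\mathcal V(t)\le Ce^{-t/\nu}\mathcal V(T_*)\qquad(t\ge T_*).
$$
*Either $\operatorname{ess\,inf}\rho(t)=0$ for all $t\ge T_*$, or $\|\rho(t)-1\|_\infty\to0$ exponentially.*

*Moreover, for every $\tau>0$ there is $\varepsilon=\varepsilon(\tau,d,\gamma,\mu,\lambda)>0$ such that one can take $T_*=\tau$ if $E_0\le\frac1{\gamma-1}+\varepsilon$.*

**Theorem 2 (structure theorem).** *Let $d=2$ and $\gamma>1$, or $d=3$ and $\gamma>3$. For every weak solution, $\Sigma$ is bounded and has upper box dimension, hence Hausdorff dimension, strictly less than one.*

A global strong solution is a weak solution whose density is bounded on $[0,T_*]$. Theorem 1 therefore gives the following.

**Corollary 3.** *For $\gamma>3/2$, every global strong solution on $\mathbb T^3$ satisfies $\sup_{t\ge0}\|\rho(t)\|_\infty<\infty$. In this range the density hypothesis in Theorems 1.1–1.3 of [WYZ] holds automatically.*

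In three dimensions we do not prove Theorem 2 for $\gamma\le3$. Nor do we treat $\gamma\le3/2$, where existence results have recently appeared [HPZ, LZ].

### Method

The scaling of (1.1) that multiplies the pressure by $K$ (see [LX]) multiplies the energy by $K^{-\alpha}$, where
$$
\alpha=\frac d2\Big(1+\frac1\gamma\Big)-1<\frac32 .
$$
We define an *excess* $\mathcal E_K$, which measures the energy above the pressure level $K$. It is a relative energy, as in [FJN]. However, the comparison field is not a strong solution. It is built from the weak solution itself by solving an elliptic system at each time, and it expands the region $\{P>K\}$ at a rate comparable to $K$. We show that a bound $\mathcal E_K\lesssim K^{-\beta}$ with $\beta>\alpha$ passes from each level to the next. It therefore suffices to verify it on a bounded range of levels, where it follows from energy decay.

Subtracting $\nu^{-1}BP$ from $u$ is the effective flux, or effective velocity, idea [H, L, SWZ, Ha]. The excess is modelled on Peetre's $K$-functional, and the iteration on those of Campanato and De Giorgi. Section 5 uses the Lions–Desjardins variable $\nu\log\rho+\Delta^{-1}\operatorname{div}(\rho u)$, as does [WYZ].

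## 2. Preliminaries

Constants may depend on $d,\gamma,\mu,\lambda,E_0$. We write $\bar f=\int f$, $D(t)=\|\nabla u(t)\|_2^2$ and $\dot f=\partial_tf+u\cdot\nabla f$. For a weight $\vartheta$, put $\langle f,g\rangle_\vartheta=\int\vartheta f\cdot g$ and $|f|_\vartheta^2=\langle f,f\rangle_\vartheta$. We have
$$
a(f,f)\simeq\|\nabla f\|_2^2,\qquad a(Bg,f)=\nu\int g\operatorname{div}f,\qquad \int_0^\infty D\le C.
$$
The operators $\nabla B$ and $B\operatorname{div}$ are bounded on $L^r$ for $1<r<\infty$.

We use the standard representatives for which $\rho$ is continuous in $L^1$ and $\rho u$ is weakly continuous [F]. We discard the null set of times at which $u(t)\notin H^1$, the momentum differs from $\rho(t)u(t)$, or the monotone representative of $E$ jumps or differs from $E(t)$. Differential inequalities are meant in distributions. By approximation, (1.2) extends to continuous, piecewise $C^1$ functions $b$ that are affine near infinity.

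Since $\gamma>d/2$, we have $2\gamma'<2^*$, where $\gamma'=\gamma/(\gamma-1)$. Also $\int\min(\rho,1)\ge c$, because $\int\rho=1$ and $\|\rho\|_\gamma\le C$. Hence, whenever $\min(\rho,1)\le\vartheta\le\rho$,
$$
|f|_\rho\le C\|f\|_{2\gamma'}\le C\|f\|_{H^1}\le C\Big(\|\nabla f\|_2+\Big|\int\vartheta f\Big|\Big). \tag{2.1}
$$
In particular $\|u\|_{H^1}^2\le CD$.

Suppose that, locally in time, $\phi\in L^\infty_tW^{1,r}$ for all $r<\infty$, $\operatorname{div}\phi\in L^\infty_{t,x}$ and $\partial_t\phi\in L^1_tL^{2\gamma'}$. Then
$$
\frac d{dt}\langle u,\phi\rangle_\rho=\langle u,\dot\phi\rangle_\rho+\int P\operatorname{div}\phi-a(u,\phi),\qquad \frac d{dt}\frac12|\phi|_\rho^2=\langle\phi,\dot\phi\rangle_\rho. \tag{2.2}
$$
To see this, mollify $\phi$ in $x$. Pass to the limit using $\rho u\in L^\infty_tL^{(2\gamma')'}$, $\rho|u|^2\in L^1_tL^r$ for some $r>1$, and dominated convergence in the pressure term. For bounded $b$ as above, $\phi=Bb(\rho)$ is admissible, because
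$$
\partial_tBb=-B\operatorname{div}(bu)-B(\tilde b\operatorname{div}u). \tag{2.3}
$$

Let $H(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma-1}$ and $\mathcal H=E-\frac1{\gamma-1}=\frac12|u|_\rho^2+\int H(\rho)$. The next lemma is the periodic version of the theorem of [PS], with essentially their proof.

**Lemma 4.** $\mathcal H(t)\le Ce^{-ct}$.

*Proof.* Let $b=\min(\rho,2)-1$, $\phi=Bb$ and $J=\langle u,\phi\rangle_\rho$. Pointwise, $b^2\le CH$ and $H\le C(P-1)b$. Thus $|J|\le C\mathcal H$. Since $\bar b\le0$ and $\bar P\ge1$,
$$
\int P(b-\bar b)=\int(P-1)b-\bar b(\bar P-1)\ge c\int H.
$$
By (2.3), $|\dot\phi|_\rho\le CD^{1/2}$. So (2.2) and Young's inequality give $J'\ge c\int H-CD$. For small $\varepsilon$ we get $(\mathcal H-\varepsilon J)'\le-c\mathcal H$ and $\mathcal H-\varepsilon J\simeq\mathcal H$. ∎

## 3. The excess

For a level $K\ge2$ put
$$
R=K^{1/\gamma},\quad\sigma=\min(\rho,R),\quad p=\min(P,K),\quad q=P-p,\quad h=\nu^{-1}Bp,\quad y=u-h.
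$$
The function $G_K(\rho)=\rho\int_0^\rho(s^\gamma-K)_+s^{-2}\,ds$ satisfies
$$
\tilde G_K=q,\qquad 0\le G_K\le\frac q{\gamma-1},\qquad G_K\ge cP\ \text{ on }\{P\ge2K\}. \tag{3.1}
$$
At each time, define vector fields $z,\zeta\in H^1$ by
$$
a(z,\phi)=K\langle\zeta,\phi\rangle_\sigma,\qquad a(\zeta,\phi)=K\langle y-z,\phi\rangle_\rho\qquad\text{for all }\phi\in H^1. \tag{3.2}
$$
Solvability is shown below. Set
$$
w=z+h,\qquad v=u-w=y-z,\qquad e^2=|v|_\rho^2+|\zeta|_\sigma^2,\qquad \mathcal E_K=\frac12e^2+\int G_K(\rho).
$$
We also need
$$
\Theta_K=\sup\Big\{\int_{\rho>R}\rho|f|^2:\|f\|_{H^1}\le1\Big\}\le C.
$$

Constant test functions in (3.2) give $\int\sigma\zeta=\int\rho v=0$. Testing the two equations with $\zeta$ and $z$ gives $\langle v,z\rangle_\rho=|\zeta|_\sigma^2$. Hence
$$
e^2=\langle v,y\rangle_\rho,\qquad e\le|y|_\rho\le CK,\qquad\mathcal E_K\le CK^2. \tag{3.3}
$$
Next, $a(\zeta,\zeta)=K\langle v,\zeta\rangle_\rho\le Ke\,(e+\Theta_K^{1/2}\|\zeta\|_{H^1})$. By (2.1),
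$$
\|\zeta\|_{H^1}^2\le CK(1+K\Theta_K)e^2. \tag{3.4}
$$
Elliptic regularity for the first equation, together with $|z|_\rho\le2|y|_\rho$, gives
$$
\|\nabla^2z\|_r\le C_rK\|\sigma\zeta\|_r\quad(1<r\le6),\qquad \|z\|_{W^{2,4}}+\|\zeta\|_{H^1}\le CK^C. \tag{3.5}
$$
In particular $z$ is Lipschitz.

These bounds prove uniqueness for (3.2). They also hold, uniformly in $N$, for its Galerkin approximation by trigonometric polynomials with frequencies in $[-N,N]^d$, since the corresponding projections are uniformly bounded on $L^r$. So the Galerkin systems are uniquely solvable. By compactness and uniqueness their solutions converge to a solution of (3.2). More precisely, $\zeta_N\to\zeta$ weakly in $H^1$ and strongly in $L^4$, and therefore $z_N\to z$ in $W^{2,4}$.

Define, linearly in a vector field $f$,
$$
Qf=f\cdot\nabla w-\nu^{-1}B\operatorname{div}(pf)-\nu^{-1}B(\tilde p\operatorname{div}f),
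$$
$$
\Gamma(f)=\int\sigma(f\cdot\nabla\zeta)\cdot\zeta+\frac R2\int_{\rho>R}|\zeta|^2\operatorname{div}f .
$$
Here $|\tilde p|\le\gamma p$. By (2.3), $Qu=\partial_th+u\cdot\nabla w$.

**Lemma 5.** *In $\mathcal D'(0,\infty)$,*
$$
\mathcal E_K'+\mathfrak m+a(v,v)+a(\zeta,\zeta)+\int q\operatorname{div}w=K\int(\rho-\sigma)\zeta\cdot v-\langle v,Qu\rangle_\rho-\Gamma(u). \tag{3.6}
$$
*In particular,*
$$
\mathcal E_K'\le CK^C(1+D). \tag{3.7}
$$

*Proof.* We first work with the Galerkin solutions and omit the index $N$. The coefficients of the Galerkin system are absolutely continuous in time, by (1.2) and (2.2), and its matrix is invertible at every time. So $z$ and $\zeta$ are locally absolutely continuous, and $w$ is admissible in (2.2).

The function $b=P/(\gamma-1)-G_K$ is affine for large $\rho$ and has $\tilde b=p$. Hence
$$
\Big(\frac12|u|_\rho^2+\int G_K\Big)'+\mathfrak m=-a(u,u)+\int p\operatorname{div}u.
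$$
Combining this with (2.2) for $\phi=w$ gives
$$
\Big(\frac12|v|_\rho^2+\int G_K\Big)'+\mathfrak m=-a(u,v)+\int p\operatorname{div}v-\int q\operatorname{div}w-\langle v,\partial_tz+Qu\rangle_\rho .
$$
Since $a(h,v)=\int p\operatorname{div}v$, the first two terms on the right add up to $-a(v,v)-a(z,v)$.

Now write $\frac12|\zeta|_\sigma^2=K^{-1}a(z,\zeta)-\frac12|\zeta|_\sigma^2$ and differentiate the right side. By (3.2), the terms containing $\partial_t\zeta$ cancel, and $K^{-1}a(\partial_tz,\zeta)=\langle v,\partial_tz\rangle_\rho$. Using (1.2) for $\sigma$, where $\tilde\sigma=-R1_{\rho>R}$, we obtain
$$
\Big(\frac12|\zeta|_\sigma^2\Big)'=\langle v,\partial_tz\rangle_\rho-\Gamma(u).
$$
Adding the two identities eliminates $\partial_tz$. Let $N\to\infty$, using the convergences above, (3.5), and dominated convergence in time. In the limit, (3.2) with $\phi=v$ and $\phi=\zeta$ gives
$$
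a(z,v)=K\langle\zeta,v\rangle_\sigma=a(\zeta,\zeta)-K\int(\rho-\sigma)\zeta\cdot v .
$$
This proves (3.6). Then (3.7) follows from (3.5), $0\le p\le K$ and Hölder's inequality. ∎

## 4. From one level to the next

Fix $\beta\in(\alpha,2)$. Constants may now depend on $\beta$. Put
$$
n=\beta+1,\quad\kappa=\frac{\beta-\alpha}2,\quad\omega=\Big(1-\frac nd\Big)_+,\quad
\delta=\frac12\min\Big\{\frac{\beta-\alpha}d,\ \frac12-\frac1{2\gamma},\ \frac{2-\beta}6\Big\}.
$$
Then $\beta+\delta<2$, $2\delta\le\kappa<1$, and
$$
\frac1\gamma-\frac{2n}d\le-1-4\delta,\qquad 2\omega+\frac1\gamma\le1-4\delta,\qquad2\omega\le3-n-4\delta. \tag{4.1}
$$
Fix $\Lambda\ge2$ with $4\Lambda^{\beta+\delta-2}\le\frac12$. A subscript minus denotes an object at level $K_-=K/\Lambda$. Put $\eta=h-h_-$.

For $M\ge1$ and $K\ge2\Lambda$, consider the following hypothesis at a given time:
$$
\mathcal E_k\le Mk^{-\beta}\quad\text{for all }2\le k\le K/\Lambda. \tag{H}
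$$
We write $X\lessapprox Y$ if $X\le C_\varepsilon M^{C_\varepsilon}K^\varepsilon Y$ for every $\varepsilon>0$. The symbols $r+$ and $r-$ denote finite exponents slightly above and below $r$, chosen according to $\varepsilon$.

**Lemma 6.** *Under (H), the following estimates hold:*
$$
\|p\|_r\lessapprox K^{(1-n/r)_+},\qquad\|\sigma\|_r\lessapprox K^{(1/\gamma-n/r)_+}\qquad(1\le r\le\infty), \tag{4.2}
$$
$$
\|\rho1_{\rho>R}\|_r\lessapprox K^{1/\gamma-n/r}\quad(1\le r\le\gamma),\qquad\Theta_K+\Theta_{K_-}\lessapprox K^{-1-4\delta}, \tag{4.3}
$$
$$
|\eta|_\rho^2\lessapprox K^{-\beta-4\delta},\qquad e\lessapprox K^{-\beta/2},\qquad\|\zeta\|_{H^1}+\|z-z_-\|_{H^1}\lessapprox K^{1-n/2}, \tag{4.4}
$$
$$
\|\sigma\zeta\|_{d+}\lessapprox K^{-\kappa},\qquad\|\nabla z\|_\infty\lessapprox K^{1-\kappa}. \tag{4.5}
$$
*For $2\le r<\infty$,*
$$
\|\nabla(z-z_-)\|_r\lessapprox K^{1-n/r-\kappa(1-2/r)},\qquad\|\nabla w\|_r\lessapprox K^{(1-n/r)_+},\qquad\|w\|_\infty\lessapprox K^\omega. \tag{4.6}
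$$

*Proof.* **Density.** We have
$$
\int_{P>k}P\le CMk^{1-n},\qquad|\{P>k\}|\le CMk^{-n}\qquad(0<k\le K). \tag{4.7}
$$
For $4\le k\le2K/\Lambda$ this follows from (3.1) and (H) at level $k/2$. For smaller $k$ it follows from the energy bound, and for larger $k$ by monotonicity. This gives (4.2) and the first part of (4.3). The second part follows from $\Theta_K\le C\|\rho1_{\rho>R}\|_{d/2+}$ and (4.1), and likewise at level $K_-$.

**Excess.** By (4.7), $\|p-p_-\|_r\lessapprox K^{1-n/r}$ for all $r\ge1$. Thus $\|\eta\|_{H^1}\lessapprox K^{1-n/2}$ and, by Sobolev's inequality, $\|\eta\|_2\lessapprox K^{1-n/2-n/d}$. Therefore
$$
|\eta|_\rho^2\le R\|\eta\|_2^2+\Theta_K\|\eta\|_{H^1}^2\lessapprox K^{-\beta-4\delta}.
$$
Using (3.2) at both levels and $\sigma_-\le\sigma$, we get
$$
\langle v,z_-\rangle_\rho=K^{-1}a(\zeta,z_-)=\Lambda^{-1}\langle\zeta_-,\zeta\rangle_{\sigma_-}\le\Lambda^{-1}e\,e_-.
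$$
Insert $y=z_-+v_--\eta$ in (3.3) to obtain
$$
e^2\le\Lambda^{-1}e\,e_-+\langle v,v_-\rangle_\rho+e|\eta|_\rho. \tag{4.8}
$$
Hence $e\le2e_-+|\eta|_\rho\lessapprox K^{-\beta/2}$, and (3.4) gives the bound on $\zeta$.

Since $z-z_-=v_--v-\eta$, we have $|z-z_-|_\rho\lessapprox K^{-\beta/2}$. By (3.2),
$$
a(z-z_-,z-z_-)\le K(e+e_-)|z-z_-|_\rho\lessapprox K^{2-n}.
$$
This completes (4.4).

**Lipschitz bound.** Hölder's inequality gives, for $d=2,3$,
$$
\|\sigma\zeta\|_d\le R^{d/4}|\zeta|_\sigma^{2-d/2}\|\zeta\|_6^{d/2-1}\lessapprox K^{-\kappa}.
$$
Interpolation with $\|\sigma\zeta\|_6\le CK^C$ gives the same bound in $L^{d+}$. Now (3.5) yields (4.5).

**Summation over levels.** Hypothesis (H) at level $K$ implies (H) at all lower levels $\ge2\Lambda$. Levels below $2\Lambda$ are controlled by (3.5). In particular $\|\nabla z_-\|_\infty\lessapprox K^{1-\kappa}$. Interpolating between $L^2$ and $L^\infty$ gives the first bound in (4.6). Summing it over the levels $K\Lambda^{-j}$ and using $\|\nabla h\|_r\le C_r\|p\|_r$ gives the second. Finally $\int\rho w=0$, so $\|w\|_\infty\le C\|\nabla w\|_{d+}$. ∎

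**Proposition 7.** *There are $C_1,c>0$, independent of $M$, with the following property. If $K\ge C_1M^{C_1}$ and (H) holds on a time interval, then on that interval*
$$
\mathcal E_K'+\mathfrak m+c\,a(v,v)+cK\Big(\mathcal E_K-4\Lambda^{-2}\mathcal E_{K/\Lambda}-K^{-\beta-\delta}\Big)\le0. \tag{4.9}
$$

*Proof.* Let $U=\|v\|_{H^1}+K^{1-n/2}$. By (2.1) and (4.4),
$$
U^2\le C\big(a(v,v)+K^{1-\beta}\big),\qquad e\lessapprox K^{-1/2}U,\qquad\|\zeta\|_{H^1}\lessapprox U.
$$
We claim that each term on the right of (3.6) is $\lessapprox K^{-2\delta}U^2$ in absolute value. The first is at most $K\Theta_K\|\zeta\|_{H^1}\|v\|_{H^1}$, which suffices by (4.3). In the other two, split $u=v+w$.

**The term $Qv$.** By (4.2) and (4.6), $\nabla w$ and $p$ are $\lessapprox K^\omega$ in $L^{d+}$, and $\lessapprox K$ in every $L^r$ with $r<\infty$. Hölder's and Sobolev's inequalities give $\|Qv\|_2\lessapprox K^\omega U$ and $\|Qv\|_{2^*-}\lessapprox KU$. By (4.1) and (4.3),
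$$
|Qv|_\rho^2\le R\|Qv\|_2^2+\|\rho1_{\rho>R}\|_{d/2+}\|Qv\|_{2^*-}^2\lessapprox K^{1-4\delta}U^2.
$$

**The term $Qw$.** For $2\le r<\infty$,
$$
\|Qw\|_r\le C\big(\|\nabla w\|_r+\|p\|_r\big)\big(\|w\|_\infty+\|\nabla w\|_{d+}\big)\lessapprox K^{\omega+(1-n/r)_+}.
$$
With $m=\max(n,2)$, it follows from (4.1)–(4.3) that
$$
\begin{aligned}
|Qw|_\rho^2&\le\|\sigma\|_{m/(m-2)}\|Qw\|_m^2+\|\rho1_{\rho>R}\|_{1+}\|Qw\|_{\infty-}^2\\
&\lessapprox K^{2\omega+1/\gamma+2-n}+K^{2\omega}\le2K^{3-n-4\delta}\le2K^{1-4\delta}U^2.
\end{aligned}
$$
Thus $|\langle v,Qu\rangle_\rho|\le e|Qu|_\rho\lessapprox K^{-2\delta}U^2$.

**The term $\Gamma$.** By (4.5),
$$
|\Gamma(v)|\le C\|\sigma\zeta\|_{d+}\|\zeta\|_{H^1}\|v\|_{H^1}\lessapprox K^{-\kappa}U^2.
$$
Since $\operatorname{div}w=\operatorname{div}z+(p-\bar p)/\nu$, we have $\|\operatorname{div}w\|_\infty\lessapprox K$. Hence
$$
|\Gamma(w)|\le R^{1/2}\|w\|_\infty\,e\,\|\nabla\zeta\|_2+\|\operatorname{div}w\|_\infty\Theta_K\|\zeta\|_{H^1}^2\lessapprox K^{-2\delta}U^2.
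$$
This proves the claim.

**Damping.** Take $C_1$ large. On $\{q>0\}$ we have $p=K$, while $\bar p\le C$. So (4.5) gives $\operatorname{div}w\ge K/(2\nu)$ there. With $\mathcal S=a(v,v)+K\int q$, the identity (3.6) now yields
$$
\mathcal E_K'+\mathfrak m+c\,\mathcal S\le K^{1-\beta-3\delta/2}. \tag{4.10}
$$
For large $C_1$ we also have $K_-\Theta_{K_-}\le1$. By (3.2) and (3.4) at level $K_-$,
$$
\langle v,v_-\rangle_\rho=K_-^{-1}a(\zeta_-,v)\le CK_-^{-1/2}e_-\,a(v,v)^{1/2}\le\Lambda^{-2}e_-^2+C\Lambda^3K^{-1}a(v,v).
$$
Inserting this in (4.8) and using Young's inequality gives
$$
e^2\le4\Lambda^{-2}e_-^2+C\Lambda^3K^{-1}a(v,v)+2|\eta|_\rho^2.
$$
By (3.1) and (4.4), therefore,
$$
\mathcal E_K\le4\Lambda^{-2}\mathcal E_{K/\Lambda}+CK^{-1}\mathcal S+K^{-\beta-2\delta}.
$$
Together with (4.10), this proves (4.9). ∎

**Proposition 8.** *There is $C_2$, independent of $M$, with the following property. Let $K_0\ge C_2M^{C_2}$, and suppose that $\mathcal E_k\le Mk^{-\beta}$ on $(t_0,t_1)$ for $2\le k\le K_0$.*

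*(a) For all $k\ge2$, we have $\mathcal E_k\le MK_0^\delta k^{-\beta-\delta}$ on $(t_0+4K_0^{-1/2},t_1)$.*

*(b) If also $\mathcal E_k(t_0)\le Mk^{-\beta}$ for all $k\ge2$, then $\mathcal E_k\le Mk^{-\beta}$ on $(t_0,t_1)$ for all $k\ge2$.*

*Proof.* (a) Put
$$
g(k)=Mk^{-\beta}\min\{1,(K_0/k)^\delta\},\quad K_j=K_0\Lambda^j,\quad s_0=t_0,\quad s_{j+1}=s_j+K_j^{-1/2}.
$$
Suppose that $\mathcal E_k\le g(k)$ on $(s_j,t_1)$ for all $2\le k\le K_j$. This is true for $j=0$. If $K_j<K\le K_{j+1}$, then (H) holds on that interval. By the choice of $\Lambda$, and for $C_2$ large,
$$
4\Lambda^{-2}g(K/\Lambda)+K^{-\beta-\delta}\le\tfrac34g(K).
$$
So (4.9) gives
$$
\mathcal E_K'\le-cK\big(\mathcal E_K-\tfrac34g(K)\big)\quad\text{on }(s_j,t_1). \tag{4.11}
$$
By (3.3), on $(s_{j+1},t_1)$ we have $\mathcal E_K\le\frac34g(K)+CK^2\exp(-cK^{1/2})$. This is at most $g(K)$ for $C_2$ large, since $g(K)\ge K^{-2}$. The induction closes, and $s_j\le t_0+4K_0^{-1/2}$ for all $j$.

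(b) Use the same induction with $g(k)=Mk^{-\beta}$ and $s_j=t_0$. Inequality (4.11) preserves the initial bound $\mathcal E_K\le g(K)$. ∎

## 5. A regularity criterion

**Proposition 9.** *Let $\beta\in(\alpha,2)$. Suppose that $\mathcal E_k\le Mk^{-\beta}$ on $(t_0,t_1)$ for all $k\ge2$. Then (1.3) holds on $(t_0+\tau,t_1)$ for every $\tau>0$. The bounds depend only on $\tau,s,\beta,M$ and $d,\gamma,\mu,\lambda,E_0$.*

*Proof.* By covering, we may assume $t_1-t_0\le2$. At each step we may discard an arbitrarily short initial time interval.

**Step 1: the velocity.** Apply Proposition 8(a) repeatedly, with $K_0$ large. The function $\delta(\beta)$ is continuous and positive on $(\alpha,2)$. So the hypothesis holds, with a new $M$, for any prescribed $\beta<2$. By (4.7), $P\in L^\infty_tL^r$ for all $r<3$.

Take $\beta$ close to $2$ and let $K=\Lambda^j\to\infty$. Integrating (4.9) gives
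$$
\int d\mathfrak m+c\int a(v,v)\,dt\le CK^{1-\beta}\to0.
$$
Thus $\mathfrak m=0$, and $z\to z_\infty:=u-\nu^{-1}BP$ in $L^2_tH^1$.

For $r=10/3$, the first exponent in (4.6) equals $1-\frac n2+\frac{\alpha+1}5$. This is negative for $n$ near $3$, because $\alpha<3/2$. Summing over levels gives $z_\infty\in L^\infty_tW^{1,10/3}$. Hence $u\in L^\infty_tW^{1,r}$ for all $r<3$, and
$$
u\in L^\infty_tL^r\quad\text{for all }r<\infty. \tag{5.1}
$$

**Step 2: a transport identity.** With $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$, put
$$
\psi=\Delta^{-1}\operatorname{div}(\rho u),\qquad\mathcal C=u_j\mathcal R_{ij}(\rho u_i)-\mathcal R_{ij}(\rho u_iu_j),\qquad W=\bar P-P+\mathcal C.
$$
By Step 1, $\nabla\psi\in L^\infty_tL^r$ for all $r<3\gamma$. So $\psi$ is bounded, and $\xi:=\rho\exp(\psi/\nu)$ is comparable to $\rho$. The momentum equation gives $\partial_t\psi\in L^\infty_tL^2$ and $\dot\psi=\nu\operatorname{div}u+W$.

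If $f$ is continuous, piecewise $C^1$ and affine near infinity, then
$$
\nu\frac d{dt}\int e^{-\psi/\nu}f(\xi)=\int e^{-\psi/\nu}\big(\xi f'(\xi)-f(\xi)\big)W. \tag{5.2}
$$
Indeed, for smooth $f$ the function $\Phi(\rho,\psi)=e^{-\psi/\nu}f(\xi)$ has bounded first derivatives and satisfies $\Phi-\rho\Phi_\rho=-\nu\Phi_\psi$. Mollify $\rho$ in $x$ and apply the chain rule. The commutator in the continuity equation tends to zero in $L^1$ by [DL], since $\rho\in L^2_{t,x}$ and $u\in L^2_tH^1$. We obtain $\frac d{dt}\int\Phi=\int\Phi_\psi(\dot\psi-\nu\operatorname{div}u)$, which is (5.2). General $f$ follow by approximation.

**Step 3: all finite exponents.** Suppose $P\in L^\ell_{t,x}$ with $\ell\ge2$. Let $m=\ell+\min(1,\gamma-1)$. Then $m<\gamma\ell$, so $\mathcal C\in L^m_{t,x}$ by (5.1).

Take $f(\xi)=\xi\min(\xi,A)^j$ in (5.2), with $j=\gamma(m-1)-1$. Since $\rho\xi^j\simeq P^{m-1}$, Young's inequality gives, uniformly in $A$,
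$$
\frac d{dt}\int\rho\min(\xi,A)^j+c\int_{\xi<A}P^m\le C\int(1+|\mathcal C|)^m.
$$
As $m-1\le\ell$, Chebyshev's inequality provides an early time at which $\int\rho\xi^j$ is controlled. Integrate from that time and let $A\to\infty$. We obtain $P\in L^m_{t,x}\cap L^\infty_tL^{m-1}$. By iteration, $P\in L^\infty_tL^r$ for all $r<\infty$.

**Step 4: boundedness.** Now $u\in L^\infty_tW^{1,10/3}\subset L^\infty_tC^{1/10}$. The kernel of $\mathcal R_{ij}$ is $O(|x|^{-d})$, so
$$
|\mathcal C(x)|\le C\int\frac{|u(x)-u(x')|}{|x-x'|^d}|\rho u|(x')\,dx'\le C\|u\|_{C^{1/10}}\|\rho u\|_{31}\le C. \tag{5.3}
$$
Let $Y_j=(\int\rho\xi^j)^{1/j}$, which is finite by Step 3. By (5.2) and Jensen's inequality for the probability measure $\rho\,dx$,
$$
\nu Y_j'\le Y_j\Big(\bar P+\|\mathcal C\|_\infty-e^{-\gamma\|\psi\|_\infty/\nu}\,Y_j^\gamma\Big). \tag{5.4}
$$
Thus $Y_j'\le CY_j-cY_j^{1+\gamma}$, with constants independent of $j$. After any delay $\tau'>0$, this forces $Y_j\le C(1+1/\tau')^{1/\gamma}$, whatever the initial value. Letting $j\to\infty$ shows that $\rho$ is bounded.

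**Step 5: the $H^s$ bound.** Since $\rho$ is bounded, (3.5) gives $\|\nabla^2z\|_2\le CKe\le CK^{1-\beta/2}$. Interpolating with (4.4) gives $\|z-z_-\|_{H^s}\lessapprox K^{(s-\beta)/2}$ for $1\le s\le2$. This is summable over the levels when $s<\beta$, and $\beta<2$ is arbitrary. ∎

## 6. Proof of Theorem 1

**Part (a) and the last assertion.** Take $\beta=3/2>\alpha$, $M=1$ and any $K_0\ge C_2$. For levels $2\le k\le K_0$ we have $(p-1)^2+G_k\le C(K_0)H(\rho)$ pointwise. By (3.3), $e\le|u|_\rho+C\|p-1\|_2$. Hence
$$
\mathcal E_k\le C(K_0)\,\mathcal H\qquad(2\le k\le K_0).
$$
By Lemma 4, the right side is at most $K_0^{-3/2}$ after a time $t_0$ that depends only on $K_0$ and the stated parameters. Propositions 8(a) and 9 give (1.3), with uniform bounds, on $(t_0+5K_0^{-1/2},\infty)$. This proves (a).

For the last assertion, compute all constants with the energy bound $\frac1{\gamma-1}+1$. Choose $K_0$ with $5K_0^{-1/2}<\tau$. Then choose $\varepsilon\le1$ so small that $t_0=0$ is allowed.

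**Part (b).** Let $t\ge T_*$. Since $\rho$ is bounded, Lemma 4 shows that $\rho-1$ and $P-1$ decay exponentially in every $L^r$, $r<\infty$. So does $\|u\|_2^2=|u|_\rho^2+\int(1-\rho)|u|^2$.

Hence $z_\infty$ decays exponentially in $L^2$ and, by interpolation, in every $H^s$ with $s<2$. This gives the decay of $u$ in $W^{1,r}$ for $r<2^*$. By (5.3),
$$
|\bar P-1|+\|\psi\|_\infty+\|\mathcal C\|_\infty\le Ce^{-ct}. \tag{6.1}
$$
The $Y_j$ are uniformly bounded. So (5.4) gives $\nu Y_j'\le-(Y_j-1)+Ce^{-ct}$ whenever $Y_j\ge1$. After decreasing $c$, we get $Y_j\le1+Ce^{-ct}$ uniformly in $j$. Let $j\to\infty$ and use (6.1).

**Part (c).** Take $f(\xi)=(1-\xi/\varepsilon)_+$ in (5.2) and let $\varepsilon\to0$. The function $V_0=\int_{\rho=0}e^{-\psi/\nu}$ is comparable to $\mathcal V$ and satisfies
$$
\nu V_0'=-\int_{\rho=0}e^{-\psi/\nu}(\bar P+\mathcal C).
$$
By (6.1), $|\nu V_0'+V_0|\le Ce^{-ct}V_0$. This gives the bounds on $\mathcal V$.

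Suppose now that $\operatorname{ess\,inf}\rho(t_1)>0$ for some $t_1\ge T_*$. Then $\mathcal V=0$ on $[T_*,\infty)$. Put $N_j=(\int\rho\xi^{-j})^{1/j}$ for $j\ge\gamma$. Use (5.2) with $f=\xi\max(\xi,\varepsilon)^{-j}$ on the bounded range of $\xi$. Since $W$ is bounded, Gronwall's inequality and $\varepsilon\to0$ give $N_j(t)\le e^{C|t-t_1|}N_j(t_1)$. As in (5.4),
$$
\nu N_j'\le N_j\Big(-\bar P+\|\mathcal C\|_\infty+e^{\gamma\|\psi\|_\infty/\nu}N_j^{-\gamma}\Big).
$$
When $N_j\ge1$, the right side is at most $-(N_j-1)+Ce^{-ct}N_j$. So $N_j\le1+C'e^{-c't}$, with $C',c'>0$ independent of $j$. Letting $j\to\infty$ and using (b) gives the exponential decay of $\|\rho-1\|_\infty$. ∎

## 7. Proof of Theorem 2

The hypothesis of Theorem 2 is equivalent to $\alpha<1$. We first show that the pressure is almost square integrable at almost every time.

**Lemma 10.** *Let $\alpha<1$ and $T<\infty$. For every $s\in[1,2\gamma)$ there is $\theta>0$ such that $\int_0^T\|\rho\|_s^\theta\,dt<\infty$.*

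*Proof.* Call $s$ *good* if the conclusion holds for it. Every $s\le\gamma$ is good. The function
$$
\varphi(s)=\min\Big\{\gamma+\frac s2,\ \gamma-1+\frac{2s}d\Big\}
$$
is continuous and satisfies $s<\varphi(s)<2\gamma$ on $[\gamma,2\gamma)$. It therefore suffices to show that if $s\in[\gamma,2\gamma)$ is good, with exponent $\theta$, then so is every $s_0<\varphi(s)$.

**Time windows.** Fix a small $\varepsilon>0$ and let $R$ be large. Divide $(0,T)$ into equal intervals of length $\tau\simeq R^{-s/2}$. Put $g=1+D+\|\rho\|_s^\theta\in L^1(0,T)$. Call an interval *typical* if it has two neighbours and the integral of $g$ over the three intervals is at most $R^\varepsilon\tau$. The other intervals have total length at most $CR^{-\varepsilon}$.

Fix a typical interval. Choose $t_1$ and $t_2$ in its left and right neighbours with $g(t_i)\le R^\varepsilon$, and set
$$
Z=\frac1\tau\int_{t_1}^{t_2}\!\int_{\rho\ge2R}(\rho/R)^\gamma .
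$$
In this proof, $X\preceq Y$ means $X\le C_\varepsilon R^{C\varepsilon}Y$, with $C$ independent of $\varepsilon$. The reciprocals of the exponents $r\pm$ are within $O(\varepsilon)$ of $1/r$.

**Bounds on $[t_1,t_2]$.** Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. For $1\le L\le R$ put $m_L=\int\chi(\rho/L)^2$. By (1.2), $|m_L'|\le Cm_L^{1/2}D^{1/2}$. Also $m_L(t_1)\preceq L^{-s}$. Hence, throughout $[t_1,t_2]$,
$$
|\{\rho>L\}|\preceq L^{-s}+\tau^2\preceq L^{-s}.
$$
With $S=\{\rho>R\}$ and $\sigma=\min(\rho,R)$, it follows that
$$
|S|\preceq\tau^2,\qquad\|\sigma\|_r\preceq1+R\tau^{2/r}. \tag{7.1}
$$

Next let $f(x)=x^{d/2}\chi(x/4)$. Then $|xf'-f|^2\le Cx^\gamma1_{x\ge2}$. Indeed, the left side is bounded when $d=2$, and $\gamma>3$ when $d=3$. By truncation and dominated convergence, the integrated form of (1.2) applies to $f(\rho/R)$. By Cauchy–Schwarz,
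$$
\sup_{[t_1,t_2]}\int f(\rho/R)\preceq\tau^2+\tau Z^{1/2}\le2(\tau^2+Z).
$$
Together with (7.1), this bounds $\|\rho1_S\|_{d/2}$. Interpolating with $\|\rho\|_\gamma\le C$ gives
$$
\|\rho1_S\|_{d/2+}\preceq V:=R(\tau^2+Z)^{2/d}. \tag{7.2}
$$

**Testing the momentum equation.** Let $F\in L^2$ vanish outside $S$. Then $\|BF\|_{d'-}\le C\|F\|_1\preceq\tau\|F\|_2$. By (7.1) with $1/r$ close to $2/d-1/2$, we have $\|\sigma u\|_{d+}\preceq(1+R\tau^{4/d-1})D^{1/2}$. Since $\rho\le\sigma+\rho1_S$,
$$
\begin{aligned}
|\langle u,BF\rangle_\rho|&\le\|\sigma u\|_{d+}\|BF\|_{d'-}+C\|\rho1_S\|_{d/2+}\|u\|_{H^1}\|BF\|_{H^1}\\
&\preceq(\tau+V)D^{1/2}\|F\|_2 .
\end{aligned} \tag{7.3}
$$
Let $b=\chi(\rho/2R)$. Both $b$ and $\tilde b$ are bounded and vanish outside $S$. The same splitting of $\rho$ gives
$$
\int\rho|u|\big(|u||\nabla Bb|+|B\operatorname{div}(bu)|\big)\le C\big(R\|b\|_{d/2+}+\|\rho1_S\|_{d/2+}\big)D\preceq VD. \tag{7.4}
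$$
By (2.2) and (2.3),
$$
\int Pb=\frac d{dt}\langle u,Bb\rangle_\rho+\bar P\bar b+\nu\int b\operatorname{div}u-\big\langle u,\ u\cdot\nabla Bb-B\operatorname{div}(bu)-B(\tilde b\operatorname{div}u)\big\rangle_\rho .
$$
Integrate over $[t_1,t_2]$ and divide by $\tau$. At the endpoints use (7.3) with $F=b$, noting that $\|b\|_2\preceq\tau$. For the last term use (7.4), and (7.3) with $F=\tilde b\operatorname{div}u$. The result is
$$
R^\gamma Z\preceq\tau+R\tau^{4/d}+RZ^{2/d}.
$$
If $d=2$, the last term is absorbed for small $\varepsilon$ and large $R$. If $d=3$, Young's inequality shows that it contributes $\preceq R^{-3(\gamma-1)}\le R^{-2\gamma}$ to $Z$. In both cases $Z\preceq R^{-\varphi(s)}$.

**Conclusion.** Fix $s_0<s_1<\varphi(s)$ and take $\varepsilon$ small. Sum over the typical intervals and apply Chebyshev's inequality. For some $\varepsilon_1>0$ we get
$$
\big|\{t\in(0,T):|\{\rho(t)\ge2R\}|>R^{-s_1}\}\big|\le CR^{-\varepsilon_1}.
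$$
Now sum over dyadic $R\ge R_0$. Outside a set of times of measure $CR_0^{-\varepsilon_1}$, we have $\|\rho(t)\|_{s_0}\le CR_0$. Thus $s_0$ is good. ∎

*Proof of Theorem 2.* By Theorem 1, $\Sigma\subset(0,T_*)$. Fix $\beta\in(\alpha,1)$, so that $n=1+\beta<2$. Put
$$
X(t)=1+D(t)+\int P(t)^n .
$$
By Lemma 10, $X^\theta\in L^1(0,T_*)$ for some $\theta>0$.

Consider a time $t_0$ with $X=X(t_0)<\infty$. For all $K\ge2$, Chebyshev's inequality and (4.1) give
$$
\int G_K\le CXK^{-\beta},\qquad K\Theta_K\le CX,\qquad\|\nabla y\|_2^2\le C(D+\|p\|_2^2)\le CXK^{1-\beta}.
$$
By (3.2)–(3.4),
$$
e^2=K^{-1}a(\zeta,y)\le C(X/K)^{1/2}\,e\,\|\nabla y\|_2.
$$
Hence $\mathcal E_K(t_0)\le\frac12MK^{-\beta}$ for all $K\ge2$, with $M=CX^2$.

Let $K_0=C_2M^{C_2}$. By (3.7), there are constants $c,N>0$ such that the condition
$$
\int_{t_0}^{t_0+\ell}(1+D)\,dt\le cX(t_0)^{-N} \tag{7.5}
$$
implies $\mathcal E_k\le Mk^{-\beta}$ on $(t_0,t_0+\ell)$ for $2\le k\le K_0$. By Propositions 8(b) and 9, every time in that interval is then regular.

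Let $A_\ell=\{t>0:(t,t+\ell)\cap\Sigma\ne\emptyset\}$ for $0<\ell<1$. Condition (7.5) fails at almost every $t\in A_\ell$. So at such $t$,
$$
\int_t^{t+\ell}(1+D)>\ell^{1/2}\qquad\text{or}\qquad X(t)^N>c\,\ell^{-1/2}.
$$
Fubini's theorem and Chebyshev's inequality give $|A_\ell|\le C\ell^{\theta_1}$ for some $\theta_1\in(0,1)$.

If $t_i$ are $\ell$-separated points of $\Sigma\cap[\ell,\infty)$, the intervals $(t_i-\ell,t_i)$ are disjoint and lie in $A_\ell$. There are therefore at most $C\ell^{\theta_1-1}$ such points. So the upper box dimension of $\Sigma$ is at most $1-\theta_1$. ∎
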